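# Closing the Cusps of Geometrically Finite Manifolds with Einstein Metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Craig showed that the toric cusps of maximal rank of an infinite-volume hyperbolic manifold can be Dehn filled by Einstein metrics without changing the conformal infinity. In dimensions $n\ge4$, we extend this to cusps of other ranks and cross-sections, and to nearby conformal infinities. We then determine which geometrically finite hyperbolic manifolds of infinite volume are limits of asymptotically hyperbolic Einstein manifolds with bounded curvature. A cusp of intermediate rank is never an obstruction. A cusp of maximal rank is an obstruction exactly when it has only finitely many Dehn fillings.

## 1. Introduction

This article is about which cusps of an infinite-volume hyperbolic manifold can be closed by Einstein metrics. We first give some background and state our results, and then outline the proofs.

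**Definition 1.** Let $M^n$ be the interior of a manifold with boundary $\bar M$, and let $g$ be a complete metric on $M$ with $ric=-(n-1)g$. We say that $g$ has *conformal infinity* $[\gamma]$ if, for a boundary defining function $y$, the metric $y^2g$ extends to a $C^2$ metric on $\bar M$ inducing the class $[\gamma]$ on the boundary. If $\bar M$ is also compact, $(M,g)$ is *asymptotically hyperbolic Einstein* (AHE).

Anderson [1] extended Thurston's Dehn filling to finite-volume hyperbolic manifolds of any dimension, and Bamler [5] gave a complete proof for any number of cusps. Craig [12] carried the construction over to infinite volume. His main theorem says that if every cusp of a geometrically finite hyperbolic manifold has cross-section $T^{n-1}$, then the cusps can be closed to give infinitely many AHE manifolds with the original conformal infinity. He remarks that the procedure adapts to some other flat cross-sections but not to all (c.f. also [1]).

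Since then, Bahuaud and Rochon [4] have deformed the conformal infinity of geometrically finite manifolds while leaving the cusps open. They exclude cusps of maximal rank, and cusps of rank 2 when $n=4$. Deformations in the presence of cusps of maximal rank are discussed in [3, §5]. Li and Liu [18] have constructed non-hyperbolic circle-invariant Einstein 4-manifolds with a toric cusp, and Dehn filled them.

We will make no assumption on the cusps. Throughout, $(N,g_0)=\mathbb H^n/\Gamma$ is geometrically finite and of infinite volume, with $n\ge4$. We write $\partial N$ for its conformal boundary, and fix a metric $\gamma_0$ in the conformal infinity. By [10], $N\cup\partial N$ is the union of a compact set and finitely many disjoint cusp regions. A cusp region of rank $k$ has the form $\{\rho\ge1\}/P$, where
$$g_0=\frac{dy^2+dz^2}{y^2},\qquad z=(t,x)\in\mathbb R^k\times\mathbb R^m,\qquad m=n-1-k,\qquad \rho=\sqrt{y^2+|x|^2}.$$
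The group $P$ acts on $\mathbb R^k$ as the fundamental group of a closed flat manifold $F$. It acts on $\mathbb R^m$ through a homomorphism $A:P\to O(m)$, whose image may be infinite. The rank is *maximal* if $m=0$ and *intermediate* otherwise. Cusps of intermediate rank make $\partial N$ noncompact.

**Definition 2.** A *meridian* is an element $\sigma\neq1$ of $P$ such that $\langle\sigma\rangle$ is normal, $P/\langle\sigma\rangle$ is torsion-free, and $A(\sigma)=e^\Theta$ with $\Theta\in\mathfrak{so}(m)$, $\|\Theta\|<\pi$. Such a $\sigma$ commutes with a lattice of translations of $\mathbb R^k$, so it acts on $\mathbb R^k$ as a translation by some vector $v$. Its *length* is $|v|$ and its *twist* is $\|\Theta\|$.

We will use two kinds of cap. A *Dehn filling* glues in discs bounding a meridian. A *spherical cap* keeps the diffeomorphism type of $N$, and compactifies the corresponding end of $\partial N$ by completing each $\mathbb R^m$ to a sphere. Our main result is the following.

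**Theorem 3.** *Fix the cusp regions of $N$ and a compact set $\mathcal K\subset\partial N$ disjoint from them. Let $\epsilon>0$ be sufficiently small. At each cusp choose one of three operations:*

- (O) *leave the cusp open;*
- (D) *Dehn fill it along a meridian of length $\ell\ge1/\epsilon$ and twist at most $\epsilon$;*
- (S) *if its rank is intermediate, close it with a spherical cap of any size $\ell\ge1/\epsilon$.*

*Let $\gamma$ be a smooth metric on $\partial N$ which equals $\gamma_0$ off $\mathcal K$ and is $\epsilon$-close to $\gamma_0$ in $C^j$, where $j=j(n)$. Then the resulting manifold $M$ carries a complete Einstein metric $g$ with $|\sec|\le C(n)$. Its conformal infinity is $[\gamma]$, except in the regions of type* (S)*, where it is compactified in a way that depends only on $\ell$.*

*If no cusp is left open and* (D) *is used only at cusps of maximal rank, then $(M,g)$ is AHE. As $\epsilon\to0$, the manifolds $(M,g)$ converge to $(N,g_0)$ in the pointed smooth topology.*

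Craig's construction is the case where $\gamma=\gamma_0$ and all cusps are tori of maximal rank. One would like to say that every cusp can be closed. With bounded curvature this is false, and Theorem 3 closes all the cusps that can be closed.

**Theorem 4.** *The following are equivalent:*

1. *$N$ is a pointed smooth limit of AHE manifolds with uniformly bounded sectional curvature.*
2. *Every cusp of $N$ of maximal rank has infinitely many meridians.*

*When $n=4$, condition 2 says that the cross-section of each cusp of rank 3 has holonomy group of order at most two.*

In dimension 3 the first condition always holds, by hyperbolic methods (c.f. [15, §4]). For the Dirichlet problem we obtain:

**Corollary 5.**

(a) *Suppose $N$ is nonelementary and has a cusp of rank at least 2 for which $P$ is abelian and $\overline{A(P)}$ is connected. Then Dehn filling such cusps gives infinitely many nonisometric complete Einstein manifolds with conformal infinity $[\gamma_0]$, or with any fixed $[\gamma]$ as in Theorem 3. Every $N$ has a finite cover in which all cusps of rank at least 2 are of this kind.*

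(b) *Suppose $N$ has a cusp of maximal rank and satisfies condition 2 of Theorem 4. Then closing all cusps gives infinitely many nonisometric AHE manifolds with a common conformal infinity. If $\partial N$ is compact, this can be any class in a neighborhood of $[\gamma_0]$.*

(c) *For every $n\ge4$, some closed $(n-1)$-manifold has a nonempty open set of conformal classes, each of which bounds AHE manifolds of infinitely many homotopy types.*

As in [1] and [12], we glue in caps and perturb the result. We treat the changes in the shape of a cusp of maximal rank as separate unknowns, an idea due to Bamler [5]. The new difficulty is that caps for cusps of intermediate rank are noncompact and need not be collapsed. We must therefore exclude all decaying Einstein deformations of the models, and not only the invariant ones. We do this with a barrier, in the spirit of Graham and Lee [16]. For toral black holes, such nondegeneracy was proved in [11] for $n=4$, and for a range of masses in higher dimensions.

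When a meridian has nonzero twist, we let the radius of the black hole vary slowly, as physicists do in [7]. The obstruction in Theorem 4 comes from unwrapping the collapse along the cusp, a technique used in [1] and [2].

Our Laplacian is $\Delta=\nabla^*\nabla$, and $E(g)=ric_g+(n-1)g$. For tensors, $h=O(f)$ means that $h$ and its covariant derivatives are bounded by multiples of $f$. We write $f\asymp f'$ if the ratio is bounded above and below. Constants may depend on $N$, but not on the choices made in Theorem 3, and $o(1)$ tends to zero with $\epsilon$ uniformly in those choices.

In section 2 we build the approximate solutions, and in section 3 we set up the function spaces. Section 4 controls the inverse of the linearized operator, and section 5 proves the obstruction. We finish the proofs in section 6.

## 2. Construction of Approximate Solutions

Since $N$ is geometrically finite and has infinite volume, its critical exponent satisfies $\delta(\Gamma)<n-1$ ([20], [21]). Fix numbers
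$$\max(\delta(\Gamma),n-2)<b<b'<n-1,\qquad a=b-(n-2)\in(0,1).$$
Fix also a smooth cutoff function $\chi$, equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$.

We will use the Fefferman–Graham expansion [14]. For a metric $\gamma$ in dimension $n-1$, there is a unique polynomial $\mathcal F_y(\gamma)=\gamma+y^2\gamma_2+\cdots$ of degree at most $n-2$ such that $y^{-2}(dy^2+\mathcal F_y(\gamma))$ has $E=O(y^{n-1})$. Its coefficients are local expressions in $\gamma$.

Both kinds of cap come from one family of cohomogeneity one metrics, of the type studied by Böhm [9].

**Proposition 6.** *Let $1\le m\le n-2$ and $k=n-1-m$. On $X_m=\mathbb R^{m+1}\times\mathbb R^k$ there is a complete Einstein metric*
$$dr^2+\phi(r)^2g_{S^m}+\psi(r)^2dt^2,\qquad\psi(0)=1,$$
*with the following properties. Put $q=\psi'/\psi$ and $u=1/\psi$.*

1. *We have $0\le q<1$ and $\sec\ge-1-\frac{n-3}2(1-q^2)$.*
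2. *For every $\kappa$, $\Delta u^\kappa=(\kappa(n-1)-\kappa^2q^2)u^\kappa$.*
3. *With $y=e^{-r}$ and $t$ suitably rescaled, $u\asymp y$, and as $y\to0$ the metric is $y^{-2}(dy^2+\mathcal F_y(\gamma_S))+O(y^{b'})$. Here $\gamma_S$ is the product of a round sphere with $\mathbb R^k$.*

**Proof:** Put $p=\phi'/\phi$, $T=\phi''/\phi$, $V=\psi''/\psi$ and $U=pq$. The curvature operator is diagonal. Its eigenvalues are the negatives of $T$, $V$, $U$, $q^2$ and $Z=p^2-\phi^{-2}$. The Einstein equations are
$$T+(m-1)Z+kU=n-1,\qquad V+mU+(k-1)q^2=n-1,\qquad mT+kV=n-1.\tag{1}$$
The second says that $\Delta\log\psi=-(n-1)$, which gives property 2.

For $m=1$ we take the black hole metric
$$\frac{du^2}{u^2f}+\frac{c^2f\,d\theta^2+dt^2}{u^2},\qquad f=1-u^{n-1},\quad c=\frac{4\pi}{n-1},\quad\theta\in\mathbb R/\mathbb Z.\tag{2}$$
Here $q^2=f$, and the curvatures of the coordinate planes are
$$-1+\tfrac{(n-2)(n-3)}2u^{n-1},\qquad-1-\tfrac{n-3}2u^{n-1},\qquad-1+u^{n-1}.$$
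Properties 1 and 3 follow.

Now let $m\ge2$. In the unknowns $\xi=(\phi/r,\phi',q/r)$, the last two equations of (1) form a Briot–Bouquet system $r\xi'=G(r^2,\xi)$. It has the rest point $(1,1,\frac{n-1}{m+1})$, with eigenvalues $0,-1,-(m+1)$. So it has an even analytic solution, which defines a smooth metric near $r=0$. By the Bianchi identity, $\phi^2$ times the error in the first equation is constant, and hence zero.

Put $D=U-V$. We have $q'=V-q^2$ and $U'=-pD+q(T-U)$, while (1) gives $m(U-T)=(k-1)q'$. Differentiating the second equation of (1), we get
$$(\phi^{m+1}D)'=\frac{(k-1)(m-1)}m\,\phi^{m+1}qq',\qquad(\psi^{k+1}q')'=m\psi^{k+1}pD.$$
At $r=0$ we have $q=0$ and $q'>0$. As long as $q'>0$, the first identity gives $D\ge0$, so $p>q>0$. The second then keeps $q'$ positive. Thus $q^2<V\le U$ throughout, and (1) gives $q<1$ and
$$mU<n-1-kq^2,\qquad n-1-kU\le mT<n-1-kq^2,\qquad mZ\le n-1-kU.$$
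Hence $\sec\ge-1-\frac km(1-q^2)$. This implies property 1, because $k/m\le(n-3)/2$. The Einstein condition now bounds the curvature above as well, so the solution exists for all $r$.

Finally, with $H=mp+kq$, we have the autonomous system
$$p'=n-1+(m-1)\phi^{-2}-Hp,\qquad q'=n-1-Hq,\qquad(\phi^{-2})'=-2p\phi^{-2}.$$
Since $p>q$ and $q$ increases, $\phi^{-2}\to0$. Subtracting the first two equations shows that $p-q\to0$, and then the second gives $q\to1$. The rest point $(1,1,0)$ has eigenvalues $-2$, $-(n-1)$ and $-2(n-1)$. So the solution has an expansion in powers of $e^{-2r}$ with error $O(e^{-b'r})$. The uniqueness of $\mathcal F$ gives property 3. ∎

We now define the caps. Each is a Riemannian manifold $(Y,g_Y)$ with an action of $P$ and two functions $u$ and $s$. The first will be a weight, and the second measures how far the metric is from $g_0$.

*The spherical cap of size $\ell$.* Let $Y=X_m$. Use the coordinate $y=\ell e^{-r}$, and scale $\gamma_S$ by $\ell^2$. In stereographic coordinates it becomes
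$$\gamma_S=dt^2+\left(1+\frac{|x|^2}{4R^2}\right)^{-2}dx^2,\qquad R=\text{const}\cdot\ell.$$
The action of $P$ on $(t,x)$ extends to $Y$ through $O(m)\subset O(m+1)$. Let $s=\min(\rho/\ell,1)$, with $s=1$ off this chart.

*The Dehn cap along $\sigma$.* The Killing field $K(t,x)=(v,\Theta x)$ has $\sigma$ as its time one map, and $P$ preserves it up to sign. Its flow makes $\mathbb R^{n-1}/\langle\sigma\rangle$ a circle bundle over the orbit space $B$. The connection form is $\omega=K^\flat/|K|^2$, and $dz^2=|K|^2\omega^2+g_B$. Put $s=u=cy/|K|$, with $c$ and $f$ as in (2). On $\{u<1\}$ define
$$g_Y=g_0+\left(\frac1f-1\right)\frac{du^2}{u^2}+(f-1)\frac{c^2\omega^2}{u^2}.\tag{3}$$
Since $dy/y=du/u+d\log|K|$, this equals
$$\left[\frac{du^2}{u^2f}+\frac{c^2f\omega^2}{u^2}\right]+\frac{c^2g_B}{u^2|K|^2}+2\,\frac{du}u\,d\log|K|+(d\log|K|)^2.\tag{4}$$
Comparing with (2), we see that $g_Y$ extends smoothly to the associated disc bundle $Y$. We call its zero section $\{u=1\}$ the *core*.

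An element of $P$ which preserves an orbit of $K$ preserves a line in $\mathbb R^k$ parallel to $v$. It therefore has a power in $\langle\sigma\rangle$, and so lies in $\langle\sigma\rangle$. Thus $P/\langle\sigma\rangle$ acts freely on $Y$.

**Proposition 7.** *For small $\epsilon$, the caps have the following properties.*

1. *$Y$ is complete, and its curvature and $d\log u$ are $O(1)$.*
2. *On $\{s\le\frac12\}$ we have $g_Y-g_0=O(s^2)$ and $d\log s=O(1)$. For a Dehn cap, $g_Y-g_0=O(u^{n-1})$ there.*
3. *Let $o_i\in Y_i$, with $\epsilon\to0$, and pass to a subsequence. After pulling back by local diffeomorphisms, either $(Y_i,u,o_i)$ converges smoothly to some $(X_m,u)$, or $u(o_i)\to0$ and $(Y_i,u/u(o_i),o_i)$ converges smoothly to $(\mathbb H^n,y)$.*

**Proof:** For spherical caps this follows from Proposition 6, so consider a Dehn cap. In $\{u\le\frac12\}$, a unit hyperbolic ball has Euclidean size at most $C|K|$, and $K$ is affine with derivative $\Theta$. So $du/u$ and $c\omega/u$ are $O(1)$, and (3) gives property 2. If $u(o_i)\to0$, then $|K|$ is almost constant at the Euclidean scale $y(o_i)$. This gives the second alternative in property 3.

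Otherwise, dilate so that $|K|=c$ at a point $z_i$ under $o_i$. This does not change $\Theta$. Take coordinates from the flow of $K$ and the hyperplane through $z_i$ orthogonal to $K$. In them, (4) depends smoothly on $(K(z_i),\Theta)$, which ranges over a compact set, and for $\Theta=0$ it is (2). This gives the first alternative, and the bounds in property 1.

For completeness, note that the last two terms of (4) are $O(\epsilon)$ relative to the others, and that $|K|$ grows at most linearly. ∎

For small $\epsilon$ we have $\{\rho\le4\}\subset\{s\le\frac14\}$. We form $M$ by replacing each cusp region to be closed by $(Y\setminus\{\rho<1\})/P$. We give $M$ the metric $g_0+\chi(\rho)(g_Y-g_0)$ in these regions, and $g_0$ elsewhere. Two corrections are needed near infinity.

First, at a spherical cap let $\gamma'=dz^2+\chi(|x|)(\gamma_S-dz^2)$, and add the tensor
$$\frac{1-\chi(4y)}{y^2}\Big[\mathcal F_y(\gamma')-dz^2-\chi(\rho)\big(\mathcal F_y(\gamma_S)-dz^2\big)\Big].$$
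It is $O(\ell^{-2})$ and supported in $\{2\le\rho\le4\}$. For $\rho\le4$ and $y\le\frac12$, the corrected metric is $y^{-2}(dy^2+\mathcal F_y(\gamma'))+O(y^{b'})$. So $[\gamma']$ is the new conformal infinity in this region.

Second, near $\mathcal K$ let $y$ be the geodesic defining function of $\gamma_0$. Add $y^{-2}(\mathcal F_y(\gamma)-\mathcal F_y(\gamma_0))$, cut off at a fixed small value of $y$. Near the boundary the metric is then $y^{-2}(dy^2+\mathcal F_y(\gamma))+O(y^{n-1})$. We use only finitely many derivatives of this correction, and we choose $j(n)$ to control them.

The result is our approximate solution $g_*$. It has the conformal infinity described in Theorem 3.

To end this section, we discuss the supply of meridians and the topology of the fillings.

**Proposition 8.**

1. *If $P$ is abelian of rank $k\ge2$ and $\overline{A(P)}$ is connected, there are arbitrarily long meridians of arbitrarily small twist.*
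2. *Some finite cover of $N$ has $P$ abelian and $\overline{A(P)}$ connected at every cusp.*
3. *If $n=4$ and $k=3$, there are infinitely many meridians if and only if $F$ has holonomy of order at most two.*

**Proof:** (1) Here $P=\mathbb Z^k$, and every primitive $\sigma$ with $A(\sigma)$ near the identity is a meridian of small twist. For each $d\geq1$, the group $A(d\mathbb Z^k)$ is dense in the torus $\overline{A(P)}$, and hence equidistributed by Weyl's theorem. Let $\mathcal U$ be a small ball about the identity in this torus, of Haar measure $\mu$. Möbius inversion shows that the primitive $\sigma$ with $A(\sigma)\in\mathcal U$ have density $\mu/\zeta(k)>0$.

(2) The group $\Gamma$ is finitely generated and linear. So it has a subgroup of finite index in which the eigenvalues of each element generate a torsion-free group [19, Theorem 6.11]. In this subgroup, each cusp group acts on $\mathbb R^k$ by translations, and each $A(\nu)$ generates a group with connected closure.

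(3) Let $\Lambda\subset P$ be the lattice of translations. Meridians are primitive in $\Lambda$ and span lines invariant under the holonomy. If there are infinitely many, two such lines have the same character, so the holonomy lies in $\{\pm I_2\}\times\{\pm1\}$. It cannot contain $-I$, so it has order at most two.

Conversely, the torus is covered by (1), so suppose the holonomy is generated by an involution $\iota$. A primitive $\sigma\in\Lambda$ with $\iota\sigma=\pm\sigma$ is a meridian unless $\nu^2\in\langle\sigma\rangle$ for some $\nu\in P\setminus\Lambda$. These squares form a coset of $(1+\iota)\Lambda$ in the fixed lattice $\Lambda^+$, and this coset does not contain $0$.

If the $(-1)$-eigenspace is a plane, every primitive vector in it is thus a meridian. Otherwise $\Lambda^+$ has rank 2. Since $(1+\iota)\Lambda\supset2\Lambda^+$, the squares miss the zero class and some nonzero class of $\Lambda^+/2\Lambda^+$. Every primitive vector in the latter class is a meridian. ∎

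By van Kampen's theorem, $\pi_1(M)$ is $\Gamma$ modulo the normal closure of the chosen meridians. It is asserted in [12] that a nonelementary $N$ always gives infinitely many homotopy types. This needs a further hypothesis. A Klein combination $\Gamma=\mathbb Z^{n-1}*\mathbb Z$ is nonelementary and has one toric cusp, but all its fillings are homotopy equivalent to $T^{n-2}\vee S^1$. This is why we prove Corollary 5(c) with a specific example.

## 3. Analytic Preliminaries

Fix $\alpha\in(0,1)$. All our metrics have uniformly bounded curvature and derivatives. So we can define a local Hölder norm $\|h\|_{j,\alpha;o}$ by pulling back to a ball of fixed radius in the tangent space at $o$. Given a positive function $w$ whose values at points a unit distance apart are comparable, let $C^{j,\alpha}_w$ be the space of symmetric 2-tensors with
$$\sup_o\,w(o)^{-1}\|h\|_{j,\alpha;o}<\infty.$$
Schauder estimates hold in these spaces with uniform constants.

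We use the Bianchi gauge [8]. With $B_gh=\delta_gh+\frac12d\operatorname{tr}_gh$, let
$$\Phi_g(h)=E(g+h)+\delta^*_{g+h}B_gh,$$
$$L_gh=2D\Phi_g(0)h=\Delta h-2\mathring Rh+E(g)\circ h+h\circ E(g).$$
Here $\mathring R$ is the action of the curvature on symmetric tensors, with $\mathring Rg=ric$. We write $L_0$, $L_Y$ and $L_*$ for the operators of $g_0$, $g_Y$ and $g_*$. The operator $L_0$ is $\Delta-2$ on trace-free tensors and $\Delta+2(n-1)$ on pure traces.

**Lemma 9.** *Let $w>0$ be a smooth function on $\mathbb H^n$ with $|d\log w|\le C$ and $\Delta w\ge b(n-1-b)w$. For every $\lambda\ge0$, the operator $L_0+\lambda:C^{2,\alpha}_w\to C^{0,\alpha}_w$ is an isomorphism.*

**Proof:** By [17, Theorem C and Proposition D], $L_0+\lambda$ is Fredholm of index zero for the weight $e^{-b'd(o,\cdot)}$, and its kernel is its $L^2$ kernel. This kernel is trivial, since $\Delta\ge(n-1)^2/4>2$ by Kato's inequality. So if $f$ is supported in a unit ball about $o'$, there is a solution of $(L_0+\lambda)h=f$ with
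$$\|h\|_{2,\alpha;o}\le Ce^{-b'd(o,o')}\|f\|_{C^{0,\alpha}}.\tag{5}$$

The scalar Green's function of $\Delta-b'(n-1-b')$ is at least a positive multiple of $e^{-b'd}$. Applied to $w$, this operator gives at least a positive multiple of $w$, because $\frac{n-1}2<b<b'$. A positive supersolution dominates the potential of its source, so
$$\int_{\mathbb H^n}e^{-b'd(o,o')}w(o')\,do'\le Cw(o).\tag{6}$$
A partition of unity, together with (5) and (6), now gives a bounded right inverse.

If $h\in C_w^{2,\alpha}$ is in the kernel, cut it off at distance $R$ from $o$ and apply (5) to the commutator. This bounds $|h(o)|$ by a multiple of the part of the integral (6) where $d(o,o')\ge R-2$, which tends to zero. ∎

The lemma applies to $w=y^b$. It also applies to the Poincaré series
$$\hat w=\sum_{\nu\in\Gamma}\big(\cosh d(\cdot,\nu o_0)\big)^{-b},$$
where $o_0$ lies outside the cusp regions. The series converges because $b>\delta(\Gamma)$, and each term satisfies both inequalities by direct calculation.

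**Lemma 10.** *Near a compact subset of $\partial N$ we have $\hat w\asymp y^b$, where $y$ is a defining function. In a cusp region of rank $k$ we have $\hat w\asymp y^b\rho^{k-2b}$.*

**Proof:** The first statement holds termwise, since the orbit does not accumulate on the domain of discontinuity. For the second we may assume $\rho\ge2$. An orbit point $o'=(y',t',x')$ has $\rho'\le1$, so
$$\cosh d(\cdot,o')\asymp\frac{\rho^2+|t-t'|^2}{yy'}.$$
Since $2b>k$, the sum over the $P$-orbit of $o'$ is comparable to $(yy')^b\rho^{k-2b}$. The remaining sum of the numbers $(y')^b$ over $P\backslash\Gamma$ is finite, because $\hat w$ is. ∎

Thus $\hat w$ decays in cusps of intermediate rank, but it grows like $y^{1-a}$ in cusps of maximal rank. Let $w_0$ be a smooth weight on $N$ which is comparable to $\hat w$ outside the cusp regions, and equal to
$$w_0=y^b\rho^{\min(k,n-2)-2b}$$
inside them. Then $w_0=y^{-a}$ in cusps of maximal rank, and $w_0\asymp\hat w$ elsewhere.

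On $M$ we use the weight $w$ which equals $w_0$ outside the caps, $w_0+u^b$ on the part $\{s\le\frac12\}$ of each cap, and $u^b$ on the rest. It is uniformly bounded. In each cap,
$$u^b\le C\ell^{-b}w_0\ \text{ on }\{1\le\rho\le4\},\qquad w_0\le C\ell^{-a}s^{-a-b}u^b\ \text{ on }\{\rho\ge1,\ s\le\tfrac12\}.\tag{7}$$
The first inequality holds because $u\le Cy/\ell$. For the second, start from $w_0\le y^b\rho^{-a-b}$. In a Dehn cap this is at most $y^{-a}\le C(s\ell)^{-a}$, and in a spherical cap we have $y\asymp\ell u$ and $\rho=s\ell$.

Considering separately the cases $s^{a+b}\le\ell^{-a/2}$ and $s^{a+b}\ge\ell^{-a/2}$, we deduce that
$$s^2w_0=o(1)\,w\quad\text{on }\{\rho\ge1,\ s\le\tfrac12\}.\tag{8}$$

**Proposition 11.** *The norm of $E(g_*)$ in $C^{0,\alpha}_w$ is $o(1)$.*

**Proof:** Near $\mathcal K$ and in the gluing regions $\{1\le\rho\le4\}$, we have $w\asymp y^b$ and $E(g_*)=O(y^{b'})$. Moreover $E(g_*)=o(1)$ on $\{y\ge y_1\}$ for each fixed $y_1>0$. Since $b'>b$, this proves the claim in these regions.

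The only other error is $E(g_Y)$ in the Dehn caps. By Proposition 7 it is $O(u^{n-1})$, and it is $o(1)$ on $\{u\ge u_1\}$ for each fixed $u_1>0$. Since $n-1>b$, the same argument applies. ∎

At a cusp of maximal rank, consider the $P$-invariant tensors $\tau=y^{-2}\tau_{ij}\,dz^idz^j$ with $\tau_{ij}$ constant and trace-free. These are the trivial Einstein variations of [5]. For small $\tau$ the metric $g_0+\tau$ is hyperbolic and $B_{g_0}\tau=0$. Hence $\Phi_{g_0}(\tau)=0$ and $L_0\tau=0$. Let $\mathcal T$ be the direct sum of these finite-dimensional spaces over all cusps of maximal rank.

## 4. Control of Inverse

We invert the linearized operator first on $N$ and then on the caps, and finally we glue the inverses.

**Proposition 12.** *There is a bounded linear map $C^{0,\alpha}_{w_0}(N)\to C^{2,\alpha}_{w_0}(N)\oplus\mathcal T$, $f\mapsto(\bar h,\tau)$, such that $L_0(\bar h+\chi(\rho)\tau)=f$.*

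**Proof:** Normalize $f$ to have norm one. Since $w_0\le C\hat w$, Lemma 9 gives a solution $h\in C^{2,\alpha}_{\hat w}$ of $L_0h=f$ on $\mathbb H^n$. It is $\Gamma$-invariant by uniqueness. We only need to improve it in the cusps of maximal rank, where $|h|+|\nabla h|\le Cy^{1-a}$.

Let $\hat h$ be the average of $h$ over the torus of translations. The torus at height $y$ has diameter at most $C/y$, so $|h-\hat h|\le Cy^{-a}$. Split $\hat h$ into its tangential trace-free part, its mixed part and its two scalar parts. In the frame $(y\partial_y,y\partial_{z^i})$, their components satisfy Euler equations (c.f. [16], [12])
$$-(y\partial_y)^2e+(n-1)\,y\partial_ye+\mu e=\hat f,\qquad|\hat f|\le Cy^{-a},$$
with $\mu=0$, $n$ and $2(n-1)$ respectively.

The only indicial root in $(-1,1)$ is the root $0$ for $\mu=0$. Each equation therefore has a particular solution bounded by $Cy^{-a}$, and the bound $|e|\le Cy^{1-a}$ excludes the positive roots. Hence $|\hat h-\tau|\le Cy^{-a}$ for a unique $\tau\in\mathcal T$, and $|\tau|\le C$. The Schauder estimates for $\bar h=h-\chi(\rho)\tau$ finish the proof. ∎

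The next lemma is the nondegeneracy of the models.

**Lemma 13.** *Let $\lambda\ge0$. If $(L+\lambda)h=0$ on $X_m$ and $|h|\le Cu^b$, then $h=0$.*

**Proof:** The trace of $h$ is bounded and is annihilated by $\Delta+2(n-1)+\lambda$. So it vanishes, by the Omori–Yau maximum principle.

Suppose that $\sec\ge-\mu$ at a point, and let $h_i$ be the eigenvalues of $h$ there. As in [6, 12.71],
$$(\mathring Rh,h)=-\tfrac12\sum_{i\ne j}\sec_{ij}(h_i-h_j)^2-(n-1)|h|^2\le(n\mu-n+1)|h|^2.$$
By Proposition 6 and Kato's inequality, wherever $h\neq0$ we have
$$\Delta|h|\le Q|h|,\qquad Q=2+n(n-3)(1-q^2).$$
On the other hand, property 2 of Proposition 6 gives
$$(\Delta-Q)u^{n-2}=(n-4)q^2u^{n-2}\ge0.$$
So $|h|/u^{n-2}$ obeys the strong maximum principle wherever it is positive. It is at most $Cu^a$, and so it tends to zero as $r\to\infty$.

If $h\neq0$, we may translate along $\mathbb R^k$ and pass to a limit solution for which this ratio attains a positive maximum. The ratio is then constant, which is impossible. ∎

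**Proposition 14.** *For small $\epsilon$, the operator $L_Y:C^{2,\alpha}_{u^b}(Y)\to C^{0,\alpha}_{u^b}(Y)$ is an isomorphism with uniformly bounded inverse.*

**Proof:** For a fixed large $\lambda_0$, the function $u^b$ is a barrier for $L_Y+\lambda_0$, since $|\Delta u^b|\le Cu^b$. Solving Dirichlet problems on an exhaustion shows that this operator is onto. By the method of continuity, it suffices to prove a uniform a priori estimate for $L_Y+\lambda$ with $0\le\lambda\le\lambda_0$.

Suppose that the estimate fails along a sequence with $\epsilon\to0$. By the Schauder estimates, there are $\lambda_i\to\lambda$ and tensors $h_i$ such that $\sup|h_i|/u^b=1$ and $(L_{Y_i}+\lambda_i)h_i\to0$ in $C^{0,\alpha}_{u^b}$. Choose points $o_i$ where $|h_i|\ge\frac12u^b$, and apply property 3 of Proposition 7 to the tensors $h_i/u(o_i)^b$.

In the limit we get a nonzero solution of $(L+\lambda)h=0$. Either it lives on $X_m$ and $|h|\le Cu^b$, or it lives on $\mathbb H^n$ and $|h|\le y^b$. These cases contradict Lemmas 13 and 9 respectively. ∎

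By uniqueness, $L_Y^{-1}$ preserves $P$-invariance. Let $\eta=1-\chi(4s+1)$ in the caps and $\eta=1$ elsewhere. Thus $\eta=1$ for $s\le\frac14$, and $\eta=0$ for $s\ge\frac12$. Put $\zeta=\eta\chi(\rho)$.

**Proposition 15.** *For small $\epsilon$, the operator*
$$C^{2,\alpha}_w(M)\oplus\mathcal T\to C^{0,\alpha}_w(M),\qquad(\bar h,\tau)\mapsto L_*(\bar h+\zeta\tau),$$
*has a uniformly bounded right inverse.*

**Proof:** Let $f$ have norm one. In the $j$th cap put $f_j=\chi(u^b/w_0)f$. By (7), the cutoff is $0$ for $\rho\le4$ and $1$ for $\frac14\le s\le\frac12$, and we extend it by $1$. Put $f_0=f-\sum f_j$. Then $f_j$ is uniformly bounded in $C^{0,\alpha}_{u^b}(Y)$. The tensor $f_0$ vanishes for $s\ge\frac14$, and is uniformly bounded in $C^{0,\alpha}_{w_0}(N)$.

Let $(\bar h_0,\tau)$ be given by Proposition 12 applied to $f_0$. Then
$$L_*(\eta\bar h_0+\zeta\tau)=f_0+e_0+\sum_je_j,$$
where $e_0=L_*(\eta\bar h_0)-\eta L_0\bar h_0$, and $e_j=L_*(\zeta\tau)-\eta L_0(\chi(\rho)\tau)$ in the $j$th cap. We estimate these errors in the local $C^{0,\alpha}$ norms.

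The error $e_0$ is at most $Cs^2w_0$ in the caps and $o(1)w_0$ near $\mathcal K$, and it vanishes elsewhere. By (8), its norm in $C^{0,\alpha}_w$ is $o(1)$.

The error $e_j$ occurs only in Dehn caps of maximal rank. It is supported in $\{\rho\ge2\}$ and is at most $Cu^{n-1}$. It need not be small, but it is bounded in $C^{0,\alpha}_{u^b}(Y)$, so we can remove it with the inverse on the cap. Put
$$h_j=L_Y^{-1}(f_j-e_j),\qquad\bar h=\eta\bar h_0+\sum_j\chi(2\rho)h_j.$$
The difference $L_*(\chi(2\rho)h_j)-(f_j-e_j)$ is supported in $\{1\le\rho\le4\}$. There it is at most $Cu^b\le C\ell^{-b}w_0$, by (7).

Hence $f\mapsto(\bar h,\tau)$ is linear and uniformly bounded, and $L_*(\bar h+\zeta\tau)-f$ has norm $o(1)$. A Neumann series gives the right inverse. ∎

## 5. Cusps Which Cannot Be Closed

In this section we prove the following obstruction.

**Proposition 16.** *Suppose that $N$ has a cusp of maximal rank with only finitely many meridians. Let $M_i$ be complete Einstein manifolds with $|\sec|\le K_0$ which converge to $N$ in the pointed smooth topology. Then $M_i$ has injectivity radius zero for all large $i$.*

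Let $P$ be the group of this cusp. Fix a finite set $\Sigma\subset P$ consisting of a basis of the lattice of translations and all the meridians. Fix also a small $\epsilon_0=\epsilon_0(n)$. In this section, $t$ is a real variable.

A *collar of size $\delta$* in $(M,g)$ consists of the following data:

- an isometric action of $P$ on $\mathbb R^{n-1}$, affinely conjugate to the original one, in which the elements of $\Sigma$ translate by at most $\delta$;
- a $P$-invariant local diffeomorphism $\mathbb R^{n-1}\times[-1,1]\to M$ which pulls $g$ back to within $\epsilon_0$, in $C^2$, of $dt^2+e^{-2t}dz^2$.

A collar of small size $\delta$ yields a nonconstant geodesic loop of length at most $2\delta$. For any fixed $\delta_0>0$, the manifolds $M_i$ eventually have collars of size $\delta_0$. So the proposition follows by iterating the next lemma.

**Lemma 17.** *There is a $\delta_0>0$ such that a complete Einstein manifold with $|\sec|\le K_0$ and a collar of size $\delta\le\delta_0$ also has a collar of size $\delta/2$.*

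**Proof:** Suppose that $(M_i,g_i)$ are counterexamples with $\delta_i\to0$.

*Step 1: a homogeneous limit.* The functions $z^j$ and $e^{(n-1)t}$ are harmonic for the model metric. Replace them by the $g_i$-harmonic functions with the same boundary values and the same equivariance under $P$. By the maximum principle and the Schauder estimates, this changes them by at most $C\epsilon_0$ in $C^{2,\alpha}$. We thus obtain new equivariant coordinates $(z,t)$.

The Einstein equation is elliptic in harmonic coordinates, so a subsequence of the metrics converges smoothly on $\{|t|<1\}$. The limit is Einstein and is within $C\epsilon_0$ of the model in $C^1$. It is invariant under all translations, because the lattices become dense.

In Gaussian coordinates off the slice $t=0$, the limit is $dt^2+g_t$ with each $g_t$ flat. The shape operator $S=-\frac12g_t^{-1}g_t'$ and its trace $H$ satisfy
$$S'=HS-(n-1)I,\qquad H^2-|S|^2=(n-1)(n-2),$$
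and $S(0)$ is close to $I$. Hence either $S\equiv I$, in which case we put $t_*=\infty$, or
$$S=(\coth\vartheta)I+\frac{(n-1)\Pi-I}{\sinh\vartheta},\qquad\vartheta=(n-1)(t_*-t).\tag{9}$$
In the second case $0<t_*<\infty$, and $\Pi$ is a constant symmetric matrix with $\operatorname{tr}\Pi=\operatorname{tr}\Pi^2=1$.

*Step 2: continuation.* Pull $g_i$ back by the exponential map at any point $o_i\in M_i$, to a ball of a fixed radius $r_0=r_0(K_0)$. These metrics subconverge smoothly to an Einstein metric, which is analytic in normal coordinates [13]. Suppose that near the origin the limit agrees with the corresponding pullback of an Einstein metric $g'$. By analyticity, it then agrees with it on every ball of radius at most $r_0$ on which the exponential map of $g'$ is defined.

Let $\Psi_i:\mathbb R^{n-1}\times\mathbb R\to M_i$ be the normal exponential map of the slice $t=0$. We claim that $\Psi_i^*g_i\to dt^2+g_t$ smoothly on $\mathbb R^{n-1}\times[0,T]$ for every $T<t_*$.

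This holds for small $T$. Suppose the supremum $T_0$ of such $T$ is less than $t_*$, and apply the previous remark at $\Psi_i(0,T)$ with $T$ just below $T_0$. Geodesics depend smoothly on the metric and on their initial data, so the convergence extends a definite distance beyond $T$ near $z=0$. By periodicity it extends for all $z$, which contradicts the choice of $T_0$.

*Step 3: the case $S\equiv I$.* Here $g_t=e^{-2t}g_{t=0}$. Average the metric induced by $\Psi_i$ on the slice $t=1$ over all translations. This gives a $P$-invariant flat metric, which we make standard by a linear change of $z$. For large $i$, the restriction of $\Psi_i$ to $0\le t\le2$ is then a collar of size $e^{-1}(1+C\epsilon_0)\delta_i\le\delta_i/2$. This is a contradiction.

*Step 4: the case (9).* Let $\pi_j$ be the eigenvalues of $\Pi$. As $t\to t_*$, the tangential sectional curvatures are $-(\pi_j\pi_l+o(1))(t_*-t)^{-2}$ for $j\ne l$. They are bounded, by Step 2, so $\Pi$ is a projection of rank one. Up to a linear change of $z$ there is only one such solution. It is the universal cover of the complement of the core of $X_1$, with $t_*-t$ the distance to the core. We will use this to produce a long meridian.

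On $X_1$, the squared norm $J$ of the Weyl tensor is a positive multiple of $u^{2(n-1)}$. Along the core, its Hessian is negative definite in the two normal directions and zero in the others.

In any Riemannian manifold, consider the open set where the two lowest eigenvalues of $\nabla^2J$ are strictly below the rest. Let $\mathcal V$ be the plane field spanned by their eigenvectors, and let $\mathcal Z$ be the set of transverse zeros of the $\mathcal V$-component of $\nabla J$. Then $\mathcal Z$ is a submanifold of codimension two, and its definition is invariant under local isometries. Near the core of $X_1$, it is exactly the core. Let $\mathcal Z_i\subset M_i$ be this submanifold.

Fix a small $r_1$, much less than $r_0$, and let $t_1=t_*-r_1$. By Step 2, the pulled-back ball of radius $3r_1$ about $\Psi_i(z,t_1)$ is smoothly close to a ball in $X_1$ centered at distance $r_1$ from the core. This is uniform in $z$. So in this ball there is a unique shortest geodesic from the preimage of $\mathcal Z_i$ to the center. Its initial vector defines a smooth map $\xi_i$ from $F=\mathbb R^{n-1}/P$ to the unit normal bundle of $\mathcal Z_i$.

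The corresponding map for $X_1$ is a local diffeomorphism, and it takes the constant direction $\partial_\theta$ to the direction of the fibers. Thus, for large $i$, the map $\xi_i$ is a local diffeomorphism with uniformly bounded derivative. Since $F$ is compact, $\xi_i$ is a finite covering of a component of the unit normal bundle.

It follows that $F$ is a circle bundle over a closed manifold $F'$. Its fibers have length bounded below, and their lifts to $\mathbb R^{n-1}$ have almost constant direction. So the element $\sigma\in P$ represented by a fiber moves some point by at least a constant $c_0>0$ independent of $i$.

In particular $\sigma\ne1$, so $\sigma$ has infinite order. The homotopy sequence of the bundle then shows that $\langle\sigma\rangle$ is normal, and that $F'$ is aspherical with fundamental group $P/\langle\sigma\rangle$. This group is therefore torsion-free, and $\sigma$ is a meridian. But then $\sigma\in\Sigma$, so it translates by at most $\delta_i$. For large $i$ this is a contradiction. ∎

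## 6. Conclusions

We can now perturb the approximate solutions to exact ones.

**Proof of Theorem 3:** Write $\Phi=\Phi_{g_*}$, and let $\Xi(\bar h,\tau)=2\Phi(\bar h+\zeta\tau)$. We claim that on a fixed small ball in $C^{2,\alpha}_w\oplus\mathcal T$, this is a $C^2$ map into $C^{0,\alpha}_w$ with uniformly bounded derivatives. To see this, write
$$\Phi(\bar h+\zeta\tau)=\int_0^1D\Phi(\theta\bar h+\zeta\tau)\bar h\,d\theta+\big[\Phi(\zeta\tau)-\Phi(0)\big]+E(g_*).$$
The integral has the required bounds, since $\Phi$ is a smooth local operator and $w$ is bounded.

Next consider the bracket and its $\tau$-derivatives. Where $\zeta$ is not locally constant, they are bounded and $w$ is bounded below. Where $\zeta\equiv1$, they would vanish if the background metric were $g_0$. So they vanish there in an open cusp, and they are $O(u^{n-1})$ in a Dehn cap. This proves the claim.

Let $G$ be the right inverse of $D\Xi(0)$ given by Proposition 15. By Proposition 11, $\|\Xi(0)\|=o(1)$. So for small $\epsilon$, the map $f\mapsto f-\Xi(Gf)$ is a contraction of the ball of radius $2\|\Xi(0)\|$. Its fixed point gives $h=\bar h+\zeta\tau$ with
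$$\Phi(h)=0,\qquad\|\bar h\|_{C^{2,\alpha}_w}+|\tau|=o(1).$$
The metric $g=g_*+h$ is complete, and it is smooth by elliptic regularity. Its curvature is $o(1)$-close to that of $g_*$. So $|\sec|\le C(n)$, and $ric_g$ is uniformly negative.

Applying $B_g$ to $\Phi(h)=0$ shows that $\beta=B_{g_*}h$ satisfies $\Delta\beta=ric_g(\beta)$. Since $\beta$ is bounded, the Omori–Yau principle gives $\beta=0$. Thus $g$ is Einstein.

Near any point of the conformal boundary, $h\in C^{2,\alpha}_{y^b}$ with $b>2$. So $y^2h$ extends by zero in $C^2$, and $g$ has the same conformal infinity as $g_*$. If no cusp is open and all Dehn caps have maximal rank, then $\bar M$ is compact.

Finally, $g\to g_0$ in $C^{2,\alpha}$ on compact subsets of $N$ as $\epsilon\to0$. For Einstein metrics this implies smooth convergence in harmonic coordinates. ∎

**Proof of Theorem 4:** Suppose condition 2 holds. The meridians of a cusp of maximal rank have no twist, and they lie in a lattice, so their lengths are unbounded. Apply Theorem 3 with (D) at the cusps of maximal rank and (S) at the others, and let $\epsilon\to0$. This gives condition 1.

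Conversely, an AHE manifold has positive injectivity radius, so Proposition 16 shows that condition 1 implies condition 2. The statement for $n=4$ is part 3 of Proposition 8. ∎

**Proof of Corollary 5:** (a) Proposition 8 provides the finite cover, and meridians of small twist whose lengths tend to infinity. Fix $\gamma$, fill along these meridians, and leave the other cusps open. Suppose that infinitely many of the resulting manifolds are isometric to one of them, say $(M,g)$.

Then for suitable points $o_i$, the manifolds $(M,g,o_i)$ subconverge to $(N,g_\infty)$, where $g_\infty$ is $C^2$-close to $g_0$. The Weyl tensor of $g_\infty$ is small everywhere, while that of $g$ has a definite size along the cores. So the distance from $o_i$ to the cores tends to infinity. Hence $o_i$ leaves every compact set, and $w(o_i)\to0$.

The limit is therefore hyperbolic, and its group is either trivial or a geometric limit of conjugates of a cusp group. Such a group fixes a point at infinity, so it is virtually abelian. It cannot be isomorphic to the nonelementary group $\Gamma$.

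(b) Fix $\gamma$ and the spherical caps, and let the lengths of the meridians tend to infinity. The conformal infinity does not change. The injectivity radii are positive and tend to zero, so there are infinitely many isometry types. If $\partial N$ is compact, we may take $\mathcal K=\partial N$.

(c) Let $\Gamma_0$ be the commutator subgroup of $PSL(2,\mathbb Z)$, acting on $\mathbb H^n$. It is free of rank two, and its cusp group is generated by a commutator $e_1:z^1\mapsto z^1+6$. Adjoin the translations $e_j:z^j\mapsto z^j+10$ for $2\le j\le n-1$.

Consider the part of the box $\{-\frac12\le z^1\le\frac{11}2,\ |z^j|\le5\}$ lying outside the unit hemispheres centered at the integer points of the $z^1$-axis. Poincaré's polyhedron theorem shows that this is a fundamental domain for
$$\Gamma=\Gamma_0*_{\langle e_1\rangle}\mathbb Z^{n-1}.$$
So $N$ is geometrically finite and of infinite volume, with one cusp, whose cross-section is $T^{n-1}$.

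We have $H_1(N)=\mathbb Z^n$, where $e_1$ is zero and $e_2$ is primitive. Filling along $e_1+de_2$ therefore gives $H_1(M)=\mathbb Z^{n-1}\oplus\mathbb Z/d$. By Theorem 3, every class in a fixed neighborhood of $[\gamma_0]$ bounds an AHE metric on each of these manifolds, for all large $d$. ∎

Two questions remain open here. Theorem 4 assumes a curvature bound, and we do not know whether the other cusps of maximal rank can be closed by metrics whose curvature blows up. Also, for cusps of intermediate rank, our Dehn filling requires a small twist. If $A$ is trivial this is no restriction, and all but finitely many meridians are allowed. Meridians of large twist would need a different model.
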